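# Menger's theorem and the grid theorem when the stars are out

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Dallard, Krnc, Kwon, Milanič, Munaro, Štorgel and Wiederrecht that $K_{1,d}$-free graphs excluding a planar induced minor have bounded tree-independence number. For fixed $d$ and the $k\times k$ grid, our bound is $k^9\operatorname{polylog}k$. The main step is an induced Menger theorem with a linear bound. In a $K_{1,d}$-free graph, the maximum number of pairwise anticomplete $A$–$B$ paths and the minimum independence number of an $A$–$B$ separator differ by a factor depending only on $d$. We prove this by rounding a fractional flow, using the generating function of walks as a potential.

## 1. Introduction

A graph is *$K_{1,d}$-free* if no vertex has $d$ pairwise non-adjacent neighbours. Hermelin, Mnich, van Leeuwen and Woeginger [HMLW] made the Chudnovsky–Seymour decomposition of $K_{1,3}$-free graphs algorithmic and applied it to domination. No comparable decomposition is known for $d\ge4$. Here we prove, for every $d$, induced versions of two theorems on which graph decomposition rests: Menger's theorem and the grid theorem.

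We write $\alpha(X)$ for the independence number of $G[X]$. An *$A$–$B$ path* has one end in $A$ and the other in $B$, and may be a single vertex. An *$A$–$B$ separator* is a vertex set meeting all such paths. Two paths are *anticomplete* if they are disjoint and no edge joins them. Define

- $\nu(A,B)$: the maximum number of pairwise anticomplete $A$–$B$ paths;
- $\kappa(A,B)$: the minimum of $\alpha(Z)$ over all $A$–$B$ separators $Z$.

The *tree-independence number* $\text{tree-}\alpha(G)$ is the least $k$ such that $G$ has a tree decomposition with $\alpha(X)\le k$ for every bag $X$ [Y, DMS2]. An *induced minor* is obtained by deleting vertices and contracting edges.

### Results

**Theorem 1 (induced Menger theorem).** For every $d\ge2$ there is $c_d=2^{O(d^6\log d)}$ such that, for every $K_{1,d}$-free graph $G$ and all $A,B\subseteq V(G)$,
$$\nu(A,B)\le\kappa(A,B)\le c_d\,\nu(A,B).$$

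**Theorem 2 (subcubic witnesses).** For every $d\ge2$ there is $C$ such that every $K_{1,d}$-free graph with tree-independence number $\tau\ge C$ has an induced subgraph of maximum degree at most $3$ and treewidth at least $\tau/(\log\tau)^C$.

**Theorem 3 (induced grid theorem).** For every $d\ge2$ there is $C$ such that, for all $k\ge2$, every $K_{1,d}$-free graph $G$ without the $k\times k$ grid as an induced minor satisfies
$$\text{tree-}\alpha(G)\le Ck^9(\log k)^C.$$

Every planar graph is an induced minor of a grid, so Theorem 3 proves the conjecture of Dallard et al. [DKK+]. The exponent $9$ comes from the ordinary grid minor theorem [ChT], and any improvement there carries over.

Theorem 2 is tight up to the polylogarithmic factor. Indeed, a subcubic induced subgraph is $4$-colourable, so its treewidth is less than $4\tau$.

Section 7 gives consequences. For example, Maximum Weight Independent Set is polynomial-time solvable on $K_{1,d}$-free graphs excluding any fixed planar induced minor. Without the excluded star, the problem is NP-hard already when the $5\times5$ grid is excluded [BC].

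### Previous work

Korhonen [K] proved the induced grid theorem for graphs of bounded degree. For $K_{1,d}$-free graphs, the conjecture was known when the excluded induced minor is

- a disjoint union of triangles [AGHK];
- a wheel [CHMW];
- an induced subgraph of the $1$-subdivision of a ladder [CW];
- an apex-forest [HJ].

It was also known for outerstring graphs [BCKV] and for classes defined by finitely many forbidden induced subgraphs [DKK+]. For a general planar graph $H$, the best bound was $(\log n)^{c(d,H)}$ on $n$-vertex graphs, due to Chudnovsky, Czyżewska, Pilipczuk and Rzążewski [CCPR].

Induced Menger theorems were proved for graphs of bounded degree and graphs excluding a topological minor in [GKL, HNST]. Following a suggestion of Choi and Wiederrecht [CW], Hickingbotham and Joret [HJ] reduced the grid conjecture to a Menger-type statement. They proved that statement when an apex-forest is excluded as an induced minor. To our knowledge, no bound on $\kappa$ in terms of $\nu$ and $d$ was known for all $K_{1,d}$-free graphs.

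Theorem 1 and the reduction in [HJ] already imply the conjecture. We give a different reduction in order to obtain the bounds of Theorems 2 and 3.

### Method

If $\kappa(A,B)$ is large, there is a large fractional flow that puts little weight on each neighbourhood (Section 3). Randomized rounding would lose a factor depending on $n$. Instead, we repeatedly minimize a weighted count of the walks among undecided vertices. The Hessian of this potential has few non-negative eigenvalues (Section 4). Rerouting through the centres of stars gives more degrees of freedom than that, so a suitable minimizer leaves some vertex unused (Section 5). Iterating moves the flow into an induced subgraph of bounded degree.

The scheme follows the iterated rounding of Beck and Fiala [BF]. Barrier potentials and Hessian arguments of this general kind come from spectral sparsification and discrepancy theory; see [BSS, BLV, PV].

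## 2. Conventions and cited results

Graphs are finite and simple, and logarithms are binary. We write $x\simeq x'$ if $x$ and $x'$ are equal or adjacent. Sums over $x\simeq x'$ run over ordered pairs. For a vertex weighting $y$ we put $y(X)=\sum_{x\in X}y_x$.

In a $K_{1,d}$-free graph $\alpha(N[v])\le d$ for every $v$. Consequently,
$$\alpha(N[X])\le d|X|,\qquad\text{and}\qquad |N[v]\cap X|\le dq\ \text{ if }G[X]\text{ is }q\text{-colourable}.\tag{1}$$

The proof of Theorem 1 uses the following two results.

**(R1)** [MS] For non-negative weights $c$ on a non-empty vertex set $U$,
$$\sum_{x,x'\in U,\ x\simeq x'}c_xc_{x'}\ge c(U)^2/\alpha(U).$$

**(R2)** [GKL, Theorem 1] A graph of maximum degree at most $\Delta$ has either $k$ pairwise anticomplete $A$–$B$ paths or an $A$–$B$ separator of size at most $k(\Delta+1)^{\Delta^2+1}$.

The proofs of Theorems 2 and 3 use four more.

**(R3)** (The cut-matching game [KRV].) There is an absolute constant $C_0$ with the following property. Let $X$ be a set of even size $k\ge2$. To each partition of $X$ into two equal halves, assign a perfect matching between the halves. Then there is a sequence of at most $C_0\log^2k$ such partitions whose matchings form a multigraph in which at least $|Y|/C_0$ edges leave every $Y\subseteq X$ with $|Y|\le k/2$.

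**(R4)** [CC] Every graph of treewidth at least $t$ has a subgraph of maximum degree at most $3$ and treewidth $\Omega(t/\operatorname{polylog}t)$.

**(R5)** [K, Section 3] For every $\Delta$ there is $C$ such that every graph of maximum degree at most $\Delta$ and treewidth at least $t\ge C$ has an induced subgraph $H$ with these properties:

- $H$ has maximum degree at most $3$ and treewidth at least $t/(\log t)^C$;
- if $H$ has the $(k+2)\times(k+2)$ grid as a minor, then it has the $k\times k$ grid as an induced minor.

Here $H$ is Korhonen's *sparsifiable* subgraph. In the arXiv version, the treewidth bound is in the proof of Lemma 4, and the second property follows from Lemma 2.

**(R6)** [ChT] A graph with no $k\times k$ grid minor has treewidth $O(k^9\operatorname{polylog}k)$.

## 3. A fractional Menger theorem

Related linear programs are used, with polylogarithmic losses, in [CEL]. In star-free graphs, a Vitali covering argument loses only a constant.

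**Lemma 4.** Let $G$ be $K_{1,d}$-free and let $A,B\subseteq V(G)$. There are weights $f(P)\ge0$ on the $A$–$B$ paths, of total weight $|f|\ge\kappa(A,B)/(3d^2)$, such that
$$\sum_P f(P)\,|V(P)\cap N[v]|\le1\qquad\text{for every }v\in V(G).\tag{2}$$

*Proof.* Maximize $|f|$ subject to (2). By linear programming duality, there are $z_v\ge0$ with $\sum_vz_v=|f|$ such that the vertex lengths $\ell_x=z(N[x])$ give every $A$–$B$ path length at least $1$.

Let $V_0$ be the set of vertices reachable from $A$. For $x\in V_0$, let $D_x$ be the least length of a path from $A$ to $x$, counting both ends. Put
$$J_x=[D_x-\ell_x,\ D_x].$$
If $x,x'$ are adjacent, then $D_{x'}-\ell_{x'}\le D_x$ and $D_x-\ell_x\le D_{x'}$, so $J_x$ meets $J_{x'}$. Also $0\in J_a$ for $a\in A$, and $D_b\ge1$ for $b\in B\cap V_0$. Thus the intervals along any $A$–$B$ path cover $[0,1]$. It follows that
$$Z_\theta=\{x\in V_0:\theta\in J_x\}$$
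is an $A$–$B$ separator for each $\theta\in[0,1]$.

Choose a maximal independent subset $X$ of $V_0$ greedily, in non-increasing order of $\ell$. Each $x\in V_0$ has some $v\in X\cap N[x]$ with $\ell_v\ge\ell_x$. Then $J_x\subseteq J_v^*$, where $J_v^*$ is the interval concentric with $J_v$ and three times as long. Hence $Z_\theta\subseteq N[X_\theta]$, where $X_\theta=\{v\in X:\theta\in J_v^*\}$. By (1),
$$\kappa(A,B)\le d\int_0^1|X_\theta|\,d\theta\le3d\,\ell(X)=3d\sum_vz_v|N[v]\cap X|\le3d^2|f|.\qquad\blacksquare$$

## 4. The potential

In this section $G$ is an arbitrary graph. For $u\in[0,1]$ put $\psi(u)=2u-u^{5/4}$. Then $\psi(0)=0$ and $\psi(1)=1$, and on $(0,1]$ we have
$$u\le\psi(u)\le2u,\qquad0<\psi'(u)\le2,\qquad\psi''(u)=-\tfrac5{16}u^{-3/4}.\tag{3}$$

For $y\in[0,1]^{V(G)}$ define
$$\Phi(y)=\sum_{j\ge0}\ \sum_{x_0\simeq x_1\simeq\dots\simeq x_j}\psi(y_{x_0})\psi(y_{x_1})\cdots\psi(y_{x_j})\ \in[0,\infty].$$

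The function $\Phi$ is non-decreasing in each coordinate. It is lower semicontinuous, being a sum of non-negative continuous functions. If $y(N[v])\le1/4$ for all $v$, then the $j$th term is at most $2^{-j}|V(G)|$, so $\Phi(y)$ is finite.

**Lemma 5.** Suppose that $\Phi(y)<\infty$ and that $U=\{x:y_x>0\}$ is non-empty. Then $y_x<1$ for all $x$. Regard $\Phi$ as a function of the coordinates in $U$, with the other coordinates fixed at zero. This function is smooth near $y$, and its Hessian at $y$ is negative definite on a subspace of $\mathbb R^U$ of codimension at most
$$2^{11}\sqrt{|U|\,\alpha(U)}.$$

*Proof.* All vectors and matrices are indexed by $U$. Put $c_x=\psi(y_x)$, $\sigma_x=\sqrt{c_x}$ and $C=\operatorname{diag}(c)$. Let $M$ be the $0/1$ matrix of the relation $\simeq$, and let $T=C^{1/2}MC^{1/2}$. Then
$$\Phi(y)=\sum_{j\ge0}\sigma^{\mathsf T}T^j\sigma.$$

*Step 1: consequences of finiteness.* Let $\rho$ be the spectral radius of $T$. By Perron–Frobenius, $\rho$ has a non-negative unit eigenvector $v$. Since $\sigma\ge\varepsilon v$ entrywise for some $\varepsilon>0$, we get $\Phi(y)\ge\varepsilon^2\sum_j\rho^j$. Therefore $\rho<1$.

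In particular $c_x=T_{xx}<1$, so $y_x<1$. Moreover $\Phi=\sigma^{\mathsf T}(I-T)^{-1}\sigma$ is smooth near $y$. Applying $T\preceq I$ to the vector $(\sigma_xa_x)_x$ gives
$$\sum_{x\simeq x'}c_xc_{x'}a_xa_{x'}\le\sum_xc_xa_x^2\qquad\text{for all }a\in\mathbb R^U.\tag{4}$$
Taking $a=\mathbf 1$ and using (R1), we obtain
$$y(U)\le c(U)\le\alpha(U).\tag{5}$$

*Step 2: the Hessian.* Let $g=(I-MC)^{-1}\mathbf 1=\sum_{j\ge0}(MC)^j\mathbf 1$. All entries of $g$ are at least $1$. Differentiating $\Phi=\mathbf 1^{\mathsf T}C(I-MC)^{-1}\mathbf 1$ gives
$$\frac{\partial\Phi}{\partial c_x}=g_x^2,\qquad\frac{\partial^2\Phi}{\partial c_x\partial c_{x'}}=2g_xg_{x'}\big[(I-MC)^{-1}M\big]_{xx'}.$$
Expanding the geometric series shows that
$$(I-MC)^{-1}M=C^{-1/2}\big((I-T)^{-1}-I\big)C^{-1/2}.$$

For $h\in\mathbb R^U$, put $w_x=g_x\psi'(y_x)h_x/\sigma_x$. The map $h\mapsto w$ is a linear bijection. By the chain rule,
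$$\tfrac12\nabla^2\Phi(y)[h,h]=w^{\mathsf T}\big((I-T)^{-1}-I\big)w+\sum_x\frac{\psi''(y_x)\psi(y_x)}{2\psi'(y_x)^2}\,w_x^2.$$
By (3), the coefficient of $w_x^2$ in the last sum is at most $-\frac5{128}y_x^{1/4}$.

Let $D$ be the diagonal matrix with entries $D_x=y_x^{1/4}/32$. Then
$$\frac1{1-D_x}-1\le\frac{y_x^{1/4}}{31}\le\frac5{128}y_x^{1/4}.$$
Hence
$$\tfrac12\nabla^2\Phi(y)[h,h]\le w^{\mathsf T}\big((I-T)^{-1}-(I-D)^{-1}\big)w.\tag{6}$$

*Step 3: counting eigenvalues.* If $P$ and $P'$ are positive definite, then $P^{-1}-P'^{-1}$ and $P'-P$ have the same inertia. To see this, write $P=E^{\mathsf T}E$ and $P'=E^{\mathsf T}\Lambda E$, with $E$ invertible and $\Lambda$ positive diagonal. The two differences are then congruent to $I-\Lambda^{-1}$ and $\Lambda-I$, respectively.

So the matrix in (6) has the same inertia as $T-D$. Its number of non-negative eigenvalues therefore equals the number of eigenvalues of $D^{-1/2}TD^{-1/2}$ that are at least $1$. This number is at most the squared Frobenius norm of that matrix, which is
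$$\sum_{x\simeq x'}\frac{c_xc_{x'}}{D_xD_{x'}}\ \le\ \sum_x\frac{c_x}{D_x^2}\ \le\ 2^{11}\sum_x\sqrt{y_x}\ \le\ 2^{11}\sqrt{|U|\,\alpha(U)}.$$
The first inequality is (4), the second uses (3), and the third uses Cauchy–Schwarz and (5). Together with (6), this proves the lemma. $\blacksquare$

## 5. Rounding the flow

Let $G$ be $K_{1,d}$-free and let $A,B\subseteq V(G)$. Put
$$Q=2^{26}d^2,\qquad R=dQ.$$

Form $G^+$ by adding a vertex $s$ adjacent to all of $A$ and a vertex $t$ adjacent to all of $B$. Fix a reference orientation of its edges. A *flow of value $m$* is a function $\varphi:E(G^+)\to\mathbb R$ with net outflow $m$ at $s$, $-m$ at $t$, and $0$ elsewhere. It *lives on* $X\subseteq V(G)$ if it vanishes on every edge incident with $V(G)\setminus X$.

**Proposition 6.** Let $f$ be non-negative weights on the $A$–$B$ paths satisfying (2), and let $m=\lfloor2^{-R-3}|f|\rfloor$. There is a set $S\subseteq V(G)$ such that $G[S]$ has maximum degree at most $R$, and some flow $\varphi$ of value $m$, with $|\varphi_e|\le1$ for all $e$, lives on $S$.

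*Proof.* We may assume $m\ge1$. We maintain three disjoint subsets of $V(G)$: the *undecided* vertices $U$, the *centres* $W$, and the *settled* vertices $S$. All other vertices have been deleted.

An undecided vertex may have a *parent*, which is one of its neighbours in $W$. The edge between them is a *parent edge*. All other edges of $G^+$ are *ordinary*. We also maintain a flow $\varphi$ of value $m$ living on $U\cup W\cup S$.

**Invariants.** The first two are combinatorial.

- **(I1)** $W$ is independent.
- **(I2)** $S$ is linearly ordered, and each $w\in S$ has fewer than $Q$ neighbours in total among $U$, $W$ and the later vertices of $S$.

By (I2), $G[S]$ is $Q$-colourable. So (1) gives $|N(x)\cap S|\le R$ for every vertex $x$. For $x\in U$ define
$$b_x=\sum_{\substack{e\ni x\\ e\text{ ordinary}}}|\varphi_e|,\qquad y_x=2^{\,R-|N(x)\cap S|}\,b_x,$$
and put $y_x=0$ for $x\notin U$. The power of two pays in advance for future changes of parent.

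A vertex $x\in U$ is incident with at most one parent edge. Conservation of flow at $x$ therefore gives
$$|\varphi_e|\le b_x\le y_x\qquad\text{for every edge }e\text{ at }x\in U,\text{ including its parent edge}.\tag{7}$$

The last invariant is the following.

- **(I3)** $|\varphi_e|\le1$ for all $e$, $\ y_x\le1$ for all $x$, and $\Phi(y)<\infty$.

**Initialization.** Let $U=V(G)$ and $W=S=\varnothing$. Extend each $A$–$B$ path $P$ to an $s$–$t$ path and send $mf(P)/|f|$ units along it. Each extended path uses at most two edges at any vertex. So (2) gives
$$y(N[v])\le2^R\cdot2\cdot\frac m{|f|}\le\frac14\qquad\text{for all }v.$$
Every edge of $G^+$ has an end in $U$, so (I3) follows from this bound and (7). The other invariants are trivial.

We now apply three operations for as long as possible.

**Operation 1.** *Suppose some $x\in U$ has no parent. If $x$ has a neighbour in $W$, make that neighbour its parent. Otherwise move $x$ from $U$ to $W$.*

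This preserves (I1) and (I2). No coordinate of $y$ increases, so it preserves (I3).

**Operation 2.** *Suppose some $w\in W$ has fewer than $Q$ neighbours in $U$. Move $w$ to the end of $S$. Its children lose their parent.*

This preserves (I1). It preserves (I2) because $w$ has no neighbour in $W$. For a child $x$ of $w$, the sum $b_x$ at most doubles by (7), while $|N(x)\cap S|$ increases by one. For any other $x\in U$, the sum $b_x$ is unchanged and $|N(x)\cap S|$ does not decrease. Thus no coordinate of $y$ increases, and (I3) is preserved.

**Operation 3.** *Suppose $U\ne\varnothing$ and neither operation above applies. Replace $\varphi$ by the flow in the following claim, and delete the vertex $x$ given there.*

> **Claim.** In this situation there is a flow of value $m$ that lives on $U\cup W\cup S$, satisfies (I3), and has $y_x=0$ for some $x\in U$.

By (7), this flow vanishes on all edges at $x$. So deleting $x$ preserves the invariants.

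*Proof of the claim.* Let $n=|U|$. Each centre has at least $Q$ neighbours in $U$. Since $W$ is independent, each vertex of $U$ has at most $d$ neighbours in $W$. Every vertex of $U$ has a parent, so $U\subseteq N[W]$. These facts and (1) give
$$|W|\le\frac{dn}Q<\frac n4,\qquad\alpha(U)\le d|W|\le2^{-26}n.\tag{8}$$

Keep $U,W,S$ and the parents fixed. Call a flow *feasible* if it has value $m$, lives on $U\cup W\cup S$, and satisfies $|\varphi_e|\le1$ and $y_x\le1$ for all $e$ and $x$. The feasible flows form a compact set. By lower semicontinuity, $\Phi(y)$ attains a minimum on this set, and by (I3) the minimum is finite.

Among the minimizers, choose $\varphi$ so that
$$F=\{e:\ e\text{ is ordinary and }\varphi_e\notin\mathbb Z\}$$
is as small as possible. Suppose for a contradiction that $y_x>0$ for all $x\in U$. By Lemma 5, also $y_x<1$ for all $x\in U$.

*There are many ways to perturb $\varphi$.* Each $x\in U$ is incident with an ordinary edge carrying non-zero flow. By (7), that edge belongs to $F$.

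Let $O$ be the set of vertices of $S\cup\{s,t\}$ that are incident with $F$. A vertex of $O$ has integral net outflow and is incident with no parent edge. It is therefore incident with at least two edges of $F$. Counting ends of edges gives
$$2|F|\ge n+2|O|.$$

Let $\mathcal C$ be the vector space of flows of value zero supported on $F$ and the $n$ parent edges. It is defined by one equation for each vertex of $U\cup W\cup O$. By (8),
$$\dim\mathcal C\ \ge\ (|F|+n)-(n+|W|+|O|)\ \ge\ \frac n2-|W|\ >\ \frac n4.\tag{9}$$

On $F$ we have $0<|\varphi_e|<1$. On parent edges we have $|\varphi_e|<1$ by (7). Also $y_x<1$ for all $x$. So for each $\delta\in\mathcal C$ and all sufficiently small $\varepsilon$ of either sign, the flow $\varphi+\varepsilon\delta$ is feasible, and no edge of $F$ changes sign. Hence there is a linear map $L:\mathcal C\to\mathbb R^U$ such that, for these $\varepsilon$,
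$$y(\varphi+\varepsilon\delta)=y(\varphi)+\varepsilon L\delta.\tag{10}$$

*The map $L$ is injective.* Suppose that $\delta\ne0$ and $L\delta=0$. The parent edges form a forest, so $\delta$ is non-zero somewhere on $F$. Increase $\varepsilon$ from $0$ until an edge of $F$ first takes an integral value in $\varphi+\varepsilon\delta$.

Up to and including that moment, (10) holds and the values on $F$ stay in $[-1,1]$. Thus $y$ is unchanged, and (7) keeps the values on parent edges in $[-1,1]$. We reach a feasible minimizer with fewer non-integral ordinary edges, contrary to the choice of $\varphi$.

*Conclusion.* By minimality and (10), the Hessian of $\Phi$ at $y$ is positive semidefinite on $L(\mathcal C)$. This subspace has dimension greater than $n/4$, by (9) and injectivity. By Lemma 5 and (8), the Hessian is negative definite on a subspace of codimension at most
$$2^{11}\sqrt{n\cdot2^{-26}n}=n/4.$$
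The two subspaces share a non-zero vector, which is impossible. This proves the claim. $\square$

**Termination.** Each vertex leaves $U$ at most once and leaves $W$ at most once. Between consecutive such events, only finitely many parents are assigned. So the process stops.

When it stops, $U=\varnothing$, since otherwise one of the operations applies. Then $W=\varnothing$, since otherwise Operation 2 applies. Thus $\varphi$ lives on $S$ and satisfies $|\varphi_e|\le1$. Every vertex has at most $R$ neighbours in $S$, as required. $\blacksquare$

### Proof of Theorem 1

Write $\nu=\nu(A,B)$ and $\kappa=\kappa(A,B)$. A separator contains a vertex from each of $\nu$ pairwise anticomplete paths, and these vertices are independent. So $\nu\le\kappa$. If $\nu=0$, the empty set is a separator, so assume $\nu\ge1$.

Take $f$ from Lemma 4, and take $m$, $S$ and $\varphi$ from Proposition 6. The induced subgraph $G[S]$ does not have $\nu+1$ pairwise anticomplete $A$–$B$ paths. By (R2), some $Z\subseteq S$ with
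$$|Z|\le(\nu+1)(R+1)^{R^2+1}$$
meets every $A$–$B$ path in $G[S]$.

In $G^+[S\cup\{s,t\}]$, at most $(R+2)|Z|$ edges are incident with $Z$, and they separate $s$ from $t$. Each carries at most one unit of flow, so $m\le(R+2)|Z|$. Hence
$$\kappa\le3d^2|f|<3d^2\,2^{R+3}(m+1)\le2^{O(R^2\log R)}\,\nu.$$
Since $R=2^{26}d^3$, the theorem follows. $\blacksquare$

## 6. From paths to grids

We first adapt the usual well-linked set argument to independence number.

**Lemma 7.** Let $k\ge1$, and let $G$ be a graph with $\text{tree-}\alpha(G)>2k$. Then $G$ has an independent set $X$ of size $k$ such that $\kappa(A,B)\ge|A|/2$ for all $A,B\subseteq X$ with $|A|=|B|$.

*Proof.* Suppose there is no such set. Write $N(D)=N[D]\setminus D$. We prove the following by induction on $|D|$.

> If $\alpha(N(D))<k$, then $G[N[D]]$ has a tree decomposition in which every bag has independence number at most $2k$ and some bag contains $N(D)$.

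Taking $D=V(G)$ then gives a contradiction.

If $\alpha(N[D])\le k$, use a single bag. Otherwise add vertices of $D$ to $N(D)$ one at a time, until the resulting set $W$ has $\alpha(W)=k$. Note that $W$ meets $D$. Let $X\subseteq W$ be independent of size $k$. By assumption there are $A,B\subseteq X$ of equal size and an $A$–$B$ separator $Z$ in $G$ with $2\alpha(Z)<|A|$.

Let $V_1$ be the union of the components of $G-Z$ that meet $A$, and let $V_2=V(G)\setminus(V_1\cup Z)$. There are no edges between $V_1$ and $V_2$. Since $A\subseteq V_1\cup Z$ and $B\subseteq V_2\cup Z$, we have
$$|X\cap V_i|\ge|A|-\alpha(Z)>\alpha(Z)\qquad(i=1,2).$$
Also $\alpha(W\cap V_i)+|X\cap V_{3-i}|\le\alpha(W)=k$. Therefore
$$\alpha\big((W\cap V_i)\cup Z\big)<k\qquad(i=1,2).$$

Put $Y=W\cup(Z\cap D)$, so that $\alpha(Y)\le2k$. Each component $D'$ of $G[D\setminus Y]$ is smaller than $D$ and lies in one $V_i$. Its neighbourhood is contained in both $Y$ and $(W\cap V_i)\cup Z$. So induction applies to $D'$. Create a bag $Y$, and for each $D'$ join it to a bag containing $N(D')$ in the decomposition of $G[N[D']]$. This gives the required decomposition. $\blacksquare$

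For the rest of this section, fix $d$ and a $K_{1,d}$-free graph $G$ for which $\tau=\text{tree-}\alpha(G)$ is sufficiently large in terms of $d$. We write $a\gtrsim\tau$ if $a\ge\tau/(\log\tau)^C$ for a constant $C$ depending only on $d$.

The next step uses the cut-matching game as in [CC].

**Lemma 8.** $G$ has an induced subgraph $H$ with maximum degree $O_d(\log^3\tau)$ and $\operatorname{tw}(H)\gtrsim\tau$.

*Proof.* Let $k$ be the largest even integer with $2k<\tau$, and take $X$ from Lemma 7. Call a family of pairwise anticomplete induced paths a *layer*. The vertices of a layer induce a bipartite graph.

Consider a partition of $X$ into equal halves $A,B$. We build a perfect matching between them, with each matched pair joined by a path. Suppose $A'\subseteq A$ and $B'\subseteq B$ are the vertices still unmatched. Lemma 7 and Theorem 1 give at least $|A'|/(2c_d)$ pairwise anticomplete $A'$–$B'$ paths. Shorten each, within its own vertex set, to an induced path with the same ends. These paths form a layer, and we match their ends. After $O_d(\log k)$ layers, all vertices are matched.

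Apply (R3) to these matchings. The paths representing the edges of the resulting multigraph form $r=O_d(\log^3k)$ layers, counted with multiplicity. Let $H$ be the subgraph induced by all their vertices. Then $H$ is $2r$-colourable, so its maximum degree is at most $2dr$ by (1). Each vertex lies on at most $r$ of the paths.

By the standard separator property of tree decompositions, there is a set $Z\subseteq V(H)$ with $|Z|\le\operatorname{tw}(H)+1$ such that each component of $H-Z$ contains at most $k/2$ vertices of $X$. Partition $X$ into its intersections with these components and the singletons of $X\cap Z$. Each part has size at most $k/2$, so some union $Y$ of parts satisfies $k/4\le|Y|\le k/2$.

At least $k/(4C_0)$ of our paths join $Y$ to $X\setminus Y$, and each of them meets $Z$. Hence
$$\operatorname{tw}(H)+1\ge\frac{k}{4C_0r}.\qquad\blacksquare$$

We now reduce the degree to a constant, using Korhonen's contraction technique [K]. Because $G$ is star-free, a bounded number of rounds suffices.

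**Lemma 9.** $G$ has an induced subgraph of maximum degree at most $d(3d+1)$ and treewidth $\gtrsim\tau$.

*Proof.* Start with the graph from Lemma 8, and let $\Delta=O_d(\log^3\tau)$ be its maximum degree. We repeatedly pass to induced subgraphs by the following step.

*Thinning.* Let $H$ be the current graph, with $\operatorname{tw}(H)\gtrsim\tau$. Suppose we are given pairwise disjoint sets $B_w$ with $w\in B_w\subseteq N_H[w]$. Contract each $B_w$ to a vertex, obtaining $H^*$. Undoing the contractions in a tree decomposition shows that
$$\operatorname{tw}(H)+1\le(\Delta+1)(\operatorname{tw}(H^*)+1).$$
By (R4), $H^*$ has a subcubic subgraph $H^\circ$ of treewidth $\gtrsim\tau$.

For each edge of $H^\circ$, choose one edge of $H$ representing it. From each $B_w$, delete all vertices except $w$ and the ends of chosen edges. At most three vertices of $B_w\setminus\{w\}$ remain, and they are adjacent to $w$. The resulting induced subgraph still has $H^\circ$ as a minor, so its treewidth is $\gtrsim\tau$.

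*The phases.* Put $q=3d+1$. We run phases $j=1,\dots,dq+1$. In phase $j$, let $U_j$ be the set of current vertices outside $X_1\cup\dots\cup X_{j-1}$, and let $X_j$ be a maximal independent subset of $U_j$.

Each vertex of $U_j\setminus X_j$ has between $1$ and $d$ neighbours in $X_j$. List them in some order. For $i=1,\dots,d$ in turn, apply thinning to the disjoint sets
$$B_w=\{w\}\cup\{\text{surviving }x\in U_j\setminus X_j:\ w\text{ is the }i\text{th vertex on the list of }x\},\qquad w\in X_j.$$
After phase $j$, each vertex of $X_j$ has at most $3d$ surviving neighbours in $U_j$. No vertex of $X_j$ is ever deleted.

Let $X=\bigcup_jX_j$. Each vertex of $X_j$ has at most $3d$ neighbours in $\bigcup_{i\ge j}X_i$, so $G[X]$ is $q$-colourable. By (1), every vertex has at most $dq$ neighbours in $X$. A surviving vertex outside $X$ would have a neighbour in each of the $dq+1$ disjoint sets $X_j$, so there is no such vertex.

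The final graph is therefore $G[X]$, and its maximum degree is at most $dq$. We thinned only $d(dq+1)$ times, so its treewidth is $\gtrsim\tau$. $\blacksquare$

### Proof of Theorems 2 and 3

Apply (R5) to the graph from Lemma 9. We obtain a subcubic induced subgraph $H$ of $G$ with $\operatorname{tw}(H)\gtrsim\tau$. This proves Theorem 2.

Now suppose that $G$ has no $k\times k$ grid as an induced minor. By (R5), $H$ has no $(k+2)\times(k+2)$ grid minor. So (R6) gives
$$\frac{\tau}{(\log\tau)^{C}}=O(k^9\operatorname{polylog}k),$$
where $C$ depends only on $d$. It follows that $\log\tau=O_d(\log k)$. Substituting this back gives the bound in Theorem 3. Values of $\tau$ that are not sufficiently large are absorbed into the constant. $\blacksquare$

## 7. Consequences

**Corollary 10.** For a hereditary class $\mathcal G$ of $K_{1,d}$-free graphs, the following are equivalent.

1. $\mathcal G$ has bounded tree-independence number.
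2. Treewidth is bounded on $\mathcal G$ by a function of the clique number.
3. The subcubic members of $\mathcal G$ have bounded treewidth.
4. Some planar graph is an induced minor of no member of $\mathcal G$.

*Proof.* Ramsey's theorem gives 1⇒2, and 2⇒3 is immediate. Theorem 2 gives 3⇒1, and Theorem 3 gives 4⇒1.

For 1⇒4, tree-independence number does not increase under induced minors [DMS2]. It is unbounded on grids, since they are bipartite and have unbounded treewidth. $\blacksquare$

Dallard, Milanič and Štorgel [DMS3] conjectured that 1 and 2 are equivalent for all hereditary classes. That is false in general [CT]. The star-free case was left open in [DKK+], even for claw-free graphs.

**Corollary 11.** Fix $d\ge4$ and a graph $H$. On $K_{1,d}$-free graphs without $H$ as an induced minor, Maximum Weight Independent Set is polynomial-time solvable if $H$ is planar, and NP-hard otherwise.

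*Proof.* If $H$ is planar, the class has bounded tree-independence number by Theorem 3. The problem is polynomial-time solvable on such classes, without a decomposition being given [Y, DMS2].

If $H$ is not planar, the class contains all subcubic planar graphs, on which the problem is NP-hard [GJ]. $\blacksquare$

Theorem 3 has three further consequences for every fixed $d$ and planar $H$.

- **Dominated separators.** Every $K_{1,d}$-free graph without $H$ as an induced minor has a balanced separator dominated by boundedly many vertices. Indeed, some bag is a balanced separator, and a maximal independent subset dominates it. This is the star-free case of the Gartland–Lokshtanov conjecture [G].
- **Induced minor testing.** One can test in polynomial time whether a $K_{1,d}$-free graph contains $H$ as an induced minor. As noted in [HJ], this follows from the grid conjecture by an argument of [CHMW].
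- **Erdős–Pósa property.** A $K_{1,d}$-free graph has either $k$ pairwise anticomplete induced minor models of $H$, or a set meeting all such models whose independence number is bounded in terms of $k$, $d$ and $H$. As noted in [HJ], this follows from the grid conjecture by an argument of [CW].

Dominating Set has no analogue of the tractable half of Corollary 11. The hard $K_{1,4}$-free instances of [HMLW] consist of three cliques and an independent set, so their tree-independence number is already at most $4$.

We have not optimized the dependence on $d$. We leave open whether $c_d$ in Theorem 1 can be taken polynomial in $d$.

## References

- [AGHK] J. Ahn, J. P. Gollin, T. Huynh, O. Kwon. A coarse Erdős–Pósa theorem. SODA 2025.
- [BC] É. Bonnet, Y. Chang. Max Independent Set remains NP-hard when excluding a planar induced minor (and more). arXiv:2609.11285.
- [BCKV] K. Bešter Štorgel, M. Choi, H. Koerts, Đ. Vasić. Tree-independence number of $K_{1,d}$-free graph classes. arXiv:2606.20256.
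- [BF] J. Beck, T. Fiala. "Integer-making" theorems. Discrete Appl. Math. 3 (1981).
- [BLV] N. Bansal, A. Laddha, S. Vempala. A unified approach to discrepancy minimization. APPROX/RANDOM 2022.
- [BSS] J. Batson, D. Spielman, N. Srivastava. Twice-Ramanujan sparsifiers. SIAM J. Comput. 41 (2012).
- [CC] C. Chekuri, J. Chuzhoy. Degree-3 treewidth sparsifiers. SODA 2015.
- [CCPR] M. Chudnovsky, J. Czyżewska, M. Pilipczuk, P. Rzążewski. Tree-independence number VII. Excluding a star. arXiv:2512.23887.
- [CEL] M. Chudnovsky, A. E S, D. Lokshtanov. (Treewidth, clique)-boundedness and poly-logarithmic tree-independence. arXiv:2510.15074.
- [CHMW] M. Choi, C. Hilaire, M. Milanič, S. Wiederrecht. Excluding an induced wheel minor in graphs without large induced stars. arXiv:2506.08829.
- [ChT] J. Chuzhoy, Z. Tan. Towards tight(er) bounds for the Excluded Grid Theorem. J. Combin. Theory Ser. B 146 (2021).
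- [CT] M. Chudnovsky, N. Trotignon. On treewidth and maximum cliques. Innov. Graph Theory 2 (2025).
- [CW] M. Choi, S. Wiederrecht. Excluding a ladder as an induced minor in graphs without induced stars. Preprint, 2025.
- [DKK+] C. Dallard, M. Krnc, O. Kwon, M. Milanič, A. Munaro, K. Štorgel, S. Wiederrecht. Treewidth versus clique number. IV. Tree-independence number of graphs excluding an induced star. arXiv:2402.11222.
- [DMS2] C. Dallard, M. Milanič, K. Štorgel. Treewidth versus clique number. II. J. Combin. Theory Ser. B 164 (2024).
- [DMS3] C. Dallard, M. Milanič, K. Štorgel. Treewidth versus clique number. III. J. Combin. Theory Ser. B 167 (2024).
- [G] P. Gartland. PhD thesis, University of California, Santa Barbara, 2023.
- [GJ] M. R. Garey, D. S. Johnson. The rectilinear Steiner tree problem is NP-complete. SIAM J. Appl. Math. 32 (1977).
- [GKL] P. Gartland, T. Korhonen, D. Lokshtanov. On induced versions of Menger's theorem on sparse graphs. arXiv:2309.08169.
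- [HJ] R. Hickingbotham, G. Joret. Induced forest minor theorem for graphs without an induced star. arXiv:2609.10406.
- [HMLW] D. Hermelin, M. Mnich, E. J. van Leeuwen, G. J. Woeginger. Domination when the stars are out. arXiv:1012.0012.
- [HNST] K. Hendrey, S. Norin, R. Steiner, J. Turcotte. On an induced version of Menger's theorem. arXiv:2309.07905.
- [K] T. Korhonen. Grid induced minor theorem for graphs of small degree. J. Combin. Theory Ser. B 160 (2023); arXiv:2203.13233.
- [KRV] R. Khandekar, S. Rao, U. Vazirani. Graph partitioning using single commodity flows. J. ACM 56 (2009).
- [MS] T. S. Motzkin, E. G. Straus. Maxima for graphs and a new proof of a theorem of Turán. Canad. J. Math. 17 (1965).
- [PV] L. Pesenti, A. Vladu. Discrepancy minimization via regularization. SODA 2023.
- [Y] N. Yolov. Minor-matching hypertree width. SODA 2018.
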